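# The moduli space of curves is of general type in characteristic p ≥ 11

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Harris–Mumford extension theorem for pluricanonical forms on $\overline M_g$ in every characteristic $p\ge 11$. It follows that in these characteristics $\overline M_g$ is of general type for all $g\ge 22$. We also prove that $M_g$ has canonical singularities in every characteristic when $g\ge150$. The main tool is a sufficient criterion of Reid–Tai type for wild, non-linear actions of arbitrary finite groups.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$. Call a rational pluricanonical form on a variety $X$ *everywhere regular* if it is regular along every prime divisor of every normal birational model of $X$. Let $P_m(X)$ be the dimension of the space of everywhere regular $m$-canonical forms. We say that $X$ is *of general type* if $\limsup P_m(X)/m^{\dim X}>0$. These are the usual notions whenever $X$ has a smooth proper model.

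Write $\overline{\mathcal M}_g$ for the stack of stable curves, $\omega$ for its canonical bundle, and $\overline M_g\supset M_g$ for the coarse spaces.

**Theorem A.** *Let $p\ge11$ and $g\ge4$. Every global section of $\omega^{\otimes m}$ on $\overline{\mathcal M}_{g,k}$ is everywhere regular, and*
$$P_m(\overline M_{g,k})\ge P_m(\overline M_{g,\mathbb C})\qquad\text{for all }m\ge1.$$
*In particular, $\overline M_{g,k}$ is of general type for all $g\ge22$. For these $g$ it is not separably uniruled, hence not separably unirational or stably rational.*

**Theorem B.** *The variety $M_{g,k}$ has canonical singularities if $p\ge11$ and $g\ge4$, and for every $p$ if $g\ge150$.*

### Previous results

Over $\mathbb C$, Harris and Mumford [HM] proved the extension theorem, and that $M_g$ is canonical, for $g\ge4$. General type is due to them and to Eisenbud and Harris [EH] for $g\ge24$, and to Farkas, Jensen and Payne [FJP] for $g=22,23$.

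The argument of [HM] uses the Reid–Tai criterion, which requires tame automorphism groups. It carries over to characteristic $p>2g+1$. That gives general type for only finitely many $g$ in each characteristic, and for none if $p\le43$. I know of no earlier result giving general type, or even irrationality, for infinitely many $g$ in a fixed positive characteristic.

Sawin [S] proved that $\overline M_{1,n}$ is not uniruled for $n\ge p\ge11$. He asked whether, in some characteristic, $\overline M_g$ is uniruled for infinitely many $g$. Theorem A answers the separable form of this question negatively for $p\ge11$.

Wild quotient singularities need not be log canonical, and this cannot be tested on cyclic subgroups [Ya]. Deciding when they are canonical is Problem 3.1 of Yasuda's list [Y1]. Representation-theoretic answers are known for linear actions of cyclic $p$-groups (Yasuda and Tanno; see [Y1, §3]), for permutation actions [Y2], and for some other special linear actions. On $\overline{\mathcal M}_g$ one must allow non-linear actions of non-abelian $p$-groups of unbounded order. Propositions 2.4 and 3.2 give a sufficient criterion in this generality.

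I do not prove general type for $p\le7$, and I do not exclude inseparable uniruledness.

### Method

The setting is that of Maugeais's study [M] of wild equivariant deformations of stable curves. He controls wild actions by comparing traces with the different. He then splits the deformation space into nodes and normalized components, keeping track of the subgroup that acts trivially on each component.

We compare trace and different for the inertia group of a divisor over the moduli space (§3), and then use a similar splitting, given by the standard local-to-global sequence (§4). Measuring a Galois lattice against a rational one, as in §3, is related to the $v$-function of the wild McKay correspondence [Y1, §7].

## 2. Weighted representations of p-groups

In this section $H$ is a finite $p$-group, and $V$ is a finite-dimensional representation of $H$ over a field $\kappa$ of characteristic $p$.

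A *weighting* of $V$ is a real filtration $V^{\ge c}=\langle x_i:\gamma_i\ge c\rangle$, given by a basis $x_i$ and real *weights* $\gamma_i$, such that
$$\sigma x_j=x_j+\sum_{\gamma_i>\gamma_j}\mu_{ij}(\sigma)\,x_i\qquad(\sigma\in H).$$
Give the function $\mu_{ij}$ the degree $\gamma_i-\gamma_j$. For a function $\phi$ on a subgroup $Q\subset H$, let $\deg\phi$ be the least weighted degree of a polynomial in the $\mu_{ij}$ that equals $\phi$ on $Q$.

A change of adapted basis is block triangular, so $\deg$ depends only on the filtration. The basis can be chosen compatible with any given flag of subspaces. Thus a subquotient representation inherits a weighting, and its coefficients are among the $\mu_{ij}$, with the same degrees.

Define two numbers:

* $D(H,V)$ is the degree of the indicator function of $\ker(H\to GL(V))$.
* $\|V\|$ is $\sum|\gamma_i|$, with one negative weight closest to $0$ omitted if there are negative weights.

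For any flag of subspaces, $\|V\|$ is at least the sum of the numbers $\|W\|$ over its graded pieces $W$.

**Definition.** $V$ is *large* for $H$ if $\|V\|\ge2D(H,V)$ for every weighting.

**Lemma 2.1.** *Let $H=H_0\supset\dots\supset H_t=1$. Let $W_1,\dots,W_t$ be distinct graded pieces, in any order, of a flag of subspaces of $V$. Suppose that $W_i$ is a subquotient representation of $H_{i-1}$, is large for $H_{i-1}$, and has kernel $H_i$. Then $V$ is faithful and large for $H$.*

*Proof.* Fix a weighting. Choose a polynomial of degree $D(H_{i-1},W_i)$ that equals the indicator of $H_i$ on $H_{i-1}$. The product of these polynomials is the indicator of $1$ on $H$. Hence
$$2D(H,V)\le\sum 2D(H_{i-1},W_i)\le\sum\|W_i\|\le\|V\|.\qquad\square$$

Let $E\subset H$ be the subgroup of central elements of order dividing $p$.

**Lemma 2.2.** *If $V$ is faithful and weighted, and $|H|=p^r$, then*
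$$D(H,V)\le(p-1)\,r\,s_0,\qquad\text{where } s_0=\max_{\chi\in\operatorname{Hom}(E,\mathbb F_p)}\deg\chi .$$

*Proof.* By a *word* we mean a map $f:H\to H$ such that $f(\sigma)$ is a fixed product of copies of $\sigma$ and of constants from $H$. Inverses are allowed, since they are positive powers. By matrix multiplication, $\mu_{ij}\circ f$ has degree at most $\gamma_i-\gamma_j$. So if $f(Q)\subset E$, then $\deg(\chi\circ f|_Q)\le\deg\chi$.

We claim that for each subgroup $Q\ne1$, some word restricts to a nontrivial homomorphism $Q\to E$. Put $Z_0=1$, and let $Z_{i+1}/Z_i$ be the group of central elements of order dividing $p$ in $H/Z_i$. Thus $Z_1=E$. For some $i$, the word $\sigma$ maps $Q$ into $Z_{i+1}$ and induces a nontrivial homomorphism $Q\to Z_{i+1}/Z_i$.

Suppose a word $f$ has this property for some $i\ge1$. There are two cases.

* If some $\rho\in H$ does not centralize $f(Q)$ modulo $Z_{i-1}$, replace $f$ by $\sigma\mapsto[f(\sigma),\rho]$. Commutation with $\rho$ induces a homomorphism $Z_{i+1}/Z_i\to Z_i/Z_{i-1}$.
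* Otherwise replace $f$ by $\sigma\mapsto f(\sigma)^p$. On the centre of $H/Z_{i-1}$, the $p$-th power is a homomorphism with kernel $Z_i/Z_{i-1}$.

In both cases the new word induces a nontrivial homomorphism $Q\to Z_i/Z_{i-1}$. The claim follows by descending induction.

Thus each $Q\neq1$ has a nonzero homomorphism $\phi:Q\to\mathbb F_p$ of degree at most $s_0$. The indicator of its kernel is $1-\phi^{p-1}$. Starting from $H$, pass to such a kernel $r$ times and multiply the resulting polynomials. $\square$

For a nilpotent operator $\theta$ with Jordan blocks of sizes $\ell_1,\ell_2,\dots$, put
$$q(\theta)=\sum_j\lfloor\ell_j^2/4\rfloor=\sum_{a\ge0}\operatorname{rank}\theta^{2a+1}.$$

**Lemma 2.3.** *If $s>0$ and $\theta V^{\ge c}\subset V^{\ge c+s}$ for all $c$, then $\|V\|\ge(q(\theta)-1)s$.*

*Proof.* For every $c$,
$$\operatorname{rank}\theta^{2a+1}\le\#\{i:\gamma_i<-c\}+\#\{i:\gamma_i\ge(2a+1)s-c\}.$$
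Integrate over $as<c<(a+1)s$ and sum over $a\ge0$. This gives $q(\theta)s\le\sum|\gamma_i|$.

The lemma follows unless the omitted weight is $-c$ with $c>s$. In that case add $c-s$ to every negative weight. This preserves the hypothesis, does not increase $\|V\|$, and makes the omitted weight $-s$. $\square$

**Proposition 2.4.** *Let $V$ be faithful and $|H|=p^r>1$. Suppose that for each nonzero homomorphism $\chi:E\to\mathbb F_p$ there is an $E$-stable flag in $V$ such that $E$ acts on $\operatorname{gr}V$ through $\chi$ and*
$$q(\theta)>2(p-1)r. \tag{1}$$
*Here $\theta$ is the action of $\sigma-1$ on $\operatorname{gr}V$, where $\chi(\sigma)=1$. Then $V$ is large.*

*Proof.* Fix a weighting and choose $\chi$ of maximal degree $s_0$. The representation $\operatorname{gr}V$ has the same weights as $V$. Choose a nonzero entry $\theta_{ij}$ for which $s=\gamma_i-\gamma_j>0$ is minimal.

Since $\theta^2$ raises weights by at least $2s$, the $(i,j)$ entry of $(1+\theta)^a$ is $a\theta_{ij}$. Thus $\theta_{ij}\chi$ is a matrix coefficient of degree $s$, and $s_0\le s$. Lemmas 2.3 and 2.2 give
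$$\|V\|\ge2(p-1)rs\ge2D(H,V).\qquad\square$$

## 3. Discrepancies of wild quotients

Let $\mathcal X$ be a smooth, separated, irreducible Deligne–Mumford stack of finite type over $k$, of dimension $N$, with trivial generic stabilizer. Let $X$ be its coarse space. Let $w$ be a divisorial valuation of $k(X)$ with a centre on $X$.

### The inertia group

Let $\mathcal O_K$ be the strict henselization of the valuation ring of $w$, and let $\kappa$ be an algebraic closure of its residue field. Let $\xi\in\mathcal X(\kappa)$ be the point over the centre of $w$.

Over the strict henselization of $X$ at that centre, $\mathcal X$ is a quotient $[U/\operatorname{Aut}\xi]$, with $U$ finite over the base [AV, Lemma 2.2.3 and its proof]. Pulling back $U$ gives a torsor over $K$. Choose a connected component $\operatorname{Spec}L$. Then $L/K$ is Galois with group $G\subset\operatorname{Aut}\xi$, and there is a $G$-equivariant map $\operatorname{Spec}\mathcal O_L\to U$.

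Normalize the valuation $v$ of $L$ by $v(K^\times)=\mathbb Z$. Let $\pi$ be a uniformizer of $L$, with $v(\pi)=1/e$. Normalize lengths so that $\mathcal O_L/(u)$ has length $v(u)$.

The residue extension is purely inseparable, so $G$ acts trivially on the residue field. Hence $\varepsilon(\sigma)=\overline{\sigma\pi/\pi}$ is a character of $G$. Its kernel $P$ is the wild inertia group, a $p$-group. We have $G=P\rtimes\langle\tau\rangle$, where $\tau$ has order $n$ prime to $p$, and $n$ divides $e$.

### Three lattices

For $K\subset K'\subset L$, the ring $\mathcal O_{K'}$ is the strict henselization of a divisorial valuation ring over the perfect field $k$. So $\Omega_{\mathcal O_{K'}/k}$ is free of rank $N$, with a basis containing $d\pi'$ for a uniformizer $\pi'$. Replacing $d\pi'$ by $d\pi'/\pi'$ gives the logarithmic lattice $\Omega^{\log}_{K'}$.

Consider two $G$-stable sublattices of $\Omega_L^{\log}$:
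$$\Omega=\Omega_K^{\log}\otimes\mathcal O_L,\qquad\Lambda=\Omega_{U/k}\otimes\mathcal O_L.$$
The representation $V=\Lambda\otimes\kappa$ of $G$ is the cotangent space of $\mathcal X$ at $\xi$.

Let $d$ be the valuation of the different of $L/K$, defined by the trace form. Since $\mathcal O_L/\mathcal O_K$ is a finite flat complete intersection, $d$ is the length of $\Omega_{\mathcal O_L/\mathcal O_K}$ (Tate; see [St, Tag 0BWG]). Therefore
$$\delta:=\operatorname{length}(\Omega_L^{\log}/\Omega)=d-1+1/e .$$

Choose a basis $f_i$ of $\Omega$ and elements $u_i\in L^\times$ such that the $x_i=u_if_i$ form a basis of $\Lambda$. Put
$$\gamma_i=v(u_i),\qquad A=\sum_i\gamma_i .$$
Let $\eta$ be a section of $\omega_{\mathcal X}^{\otimes m}$ near $\xi$, and let $v(\eta)\ge0$ be its valuation in $(\det\Lambda)^{\otimes m}$. A generator of $\det\Omega_K^{\log}$ has a simple pole at $w$, so
$$\operatorname{ord}_w\eta=v(\eta)+m(A-1). \tag{2}$$
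Also, $(\Lambda+\Omega)/\Omega$ is a submodule of $\Omega_L^{\log}/\Omega$, so
$$\sum_{\gamma_i<0}|\gamma_i|\le\delta. \tag{3}$$

Let $B$ be the ring of functions $G\to\mathcal O_L$ of the form $\sigma\mapsto\sum_l a_l\,\sigma(b_l)$, with $a_l,b_l\in\mathcal O_L$. For $u\in L^\times$ with $v(u)=c$, put $B_c=u^{-1}B$. Then $B_cB_{c'}\subset B_{c+c'}$.

Write $\sigma f_j=\sum_i\nu_{ij}(\sigma)f_i$. Since $\Omega$ has a $G$-invariant basis, $\nu(\sigma)=T^{-1}\sigma(T)$ for some $T\in GL_N(\mathcal O_L)$. Thus $\nu_{ij}\in B$, and $\nu(\sigma)$ is the identity modulo $\pi$. Now
$$\sigma x_j=\frac{\sigma u_j}{u_j}\sum_i\frac{u_j}{u_i}\,\nu_{ij}(\sigma)\,x_i. \tag{4}$$
It follows that in $V$, the vector $\sigma x_j$ equals $\varepsilon(\sigma)^{e\gamma_j}x_j$ plus terms of strictly greater weight. In particular, the $\gamma_i$ define a weighting of the representation $V$ of $P$.

**Lemma 3.1.** *If $P$ acts faithfully on $V$, then $D(P,V)\ge\delta+1-n/e$.*

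*Proof.* Put $D=D(P,V)\in\frac1e\mathbb Z$. By (4), the function $(u_j/u_i)\nu_{ij}$ is $\mathcal O_L$-valued on $G$, lies in $B_{\gamma_i-\gamma_j}$, and reduces to $\mu_{ij}$ on $P$.

Take a polynomial of degree $D$ representing the indicator of $1$ on $P$. By linear algebra its coefficients may be taken in the residue field of $L$. Lifting it gives an $\mathcal O_L$-valued function in $B_D$. Multiply this by
$$\sigma\longmapsto\frac1n\sum_{a=0}^{n-1}(\sigma\pi/\pi)^a,$$
which lies in $B_{(n-1)/e}$ and reduces to the indicator of $P$. With $c=D+(n-1)/e$, we obtain an $\mathcal O_L$-valued function in $B_c$ that reduces to the indicator of $1$ on $G$.

The module $B_c\cap\operatorname{Map}(G,\mathcal O_L)$ is stable under right translation by $G$. By Nakayama's lemma it is therefore all of $\operatorname{Map}(G,\mathcal O_L)$. So there are $u,a_l,b_l\in\mathcal O_L$ with $v(u)=c$ and
$$\sum_l a_l\,\sigma(b_l)=\begin{cases}u&\text{if }\sigma=1,\\0&\text{if }\sigma\ne1.\end{cases}$$
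For every $y$ in the inverse different,
$$uy=\sum_l a_l\operatorname{Tr}_{L/K}(b_ly)\in\mathcal O_L.$$
Hence $c\ge d=\delta+1-1/e$. $\square$

**Proposition 3.2.**

1. *If $G=1$, then $A\ge1$.*
2. *Suppose $P=1$. Write the eigenvalues of $\tau$ on $V$ as $\varepsilon(\tau)^{a_i}$ with $0\le a_i<n$. Then $A\ge\sum a_i/n$.*
3. *If $P\ne1$, and $V$ is faithful and large for $P$, then $A\ge1$.*

*Proof.* Part 1 holds because $\Lambda\subset\Omega_{\mathcal O_K/k}$. In part 2 we have $e=n$ and $\delta=0$. So $\gamma_i\ge0$ by (3), and $n\gamma_i\equiv a_i\pmod n$ by (4), after reordering.

For part 3, Lemma 3.1 gives
$$\|V\|\ge2\delta+2(1-n/e).$$
If $e>n$, then $e\ge2n$, and (3) gives $A\ge\sum|\gamma_i|-2\delta\ge1$.

Suppose $e=n$, and let $K'=L^{\langle\tau\rangle}$. Since $L/K'$ is tame, $\Omega_L^{\log}=\Omega_{K'}^{\log}\otimes\mathcal O_L$. The extension $K'/K$ has ramification index $1$. It is not étale, because it is nontrivial and $\mathcal O_K$ is strictly henselian. Consequently $\Omega_L^{\log}/\Omega$ is a nonzero direct sum of cyclic modules of integer length.

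So $\delta\ge1$. Moreover, the elementary divisors of a submodule are bounded termwise by those of the module, so (3) improves to
$$\sum_{\gamma_i<0}\lceil|\gamma_i|\rceil\le\delta .$$
If no weight is negative, then $A=\|V\|\ge2\delta\ge2$. Otherwise let $-c$ be the weight omitted from $\|V\|$. The other negative weights have total absolute value at most $\delta-\lceil c\rceil$. Hence
$$A\ge\|V\|-2(\delta-\lceil c\rceil)-c\ge2\lceil c\rceil-c\ge1.\qquad\square$$

## 4. Wild automorphisms of curves

In this section the ground field $\kappa$ is algebraically closed of characteristic $p$. Let $Y$ be a smooth projective connected curve of genus $h\ge2$, and put $W=H^0(Y,\omega_Y^{\otimes2})$. We use two known bounds.

* An abelian subgroup of $\operatorname{Aut}Y$ has order at most $4h+4$ [HKT, Theorem 11.79].
* A $p$-subgroup of $\operatorname{Aut}Y$ has order at most $\max\{4(h-1),\,4ph^2/(p-1)^2\}$ (Stichtenoth and Nakajima; see [N1, Theorem 1]). This is always at most $8h^2$, and it is at most $h^2$ if $p\ge11$.

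**Lemma 4.1.** *Let $E\subset\operatorname{Aut}Y$ be an elementary abelian $p$-group, and let $\chi:E\to\mathbb F_p$ be a nonzero homomorphism. Put $t=|E|/p$. Let $g'$ and $g''$ be the genera of $Y'=Y/\ker\chi$ and $Y/E$. Then $W$ has an $E$-stable flag such that $E$ acts on $\operatorname{gr}W$ through $\chi$, and the number $b$ of Jordan blocks satisfies*
$$b\le\frac{3h-3+t(g'-1)}p+t(1-g'')\le\frac{4h-4+|E|}p\le\frac{8h}p. \tag{5}$$

*Proof.* We use a standard filtration (compare [N2]). Let $\varphi:Z\to Z'$ be a cyclic cover of smooth curves of degree $p$, with generator $\sigma$. Let $\mathcal L$ be an equivariant line bundle with $H^1(\mathcal L)=0$. Inside $\varphi_*\mathcal L$, form
$$\mathcal L_j=\ker(\sigma-1)^{j+1}/\ker(\sigma-1)^j\qquad(0\le j<p).$$
These are line bundles, by the normal basis theorem. The operator $\sigma-1$ induces injections $\mathcal L_{p-1}\to\dots\to\mathcal L_0$ with torsion cokernels.

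The bundle $\mathcal L_{p-1}$, which is isomorphic to the image of the trace, is a quotient of $\varphi_*\mathcal L$. So $H^1(\mathcal L_{p-1})=0$, and then $H^1(\mathcal L_j)=0$ for all $j$. Thus $H^0(\mathcal L)$ has a flag with graded pieces $H^0(\mathcal L_j)$. Also $\varphi^*\mathcal L_0\subset\mathcal L$, so $\deg\mathcal L_0\le(\deg\mathcal L)/p$.

This construction respects automorphisms commuting with $\sigma$. Apply it repeatedly along a tower of degree $p$ covers from $Y$ to $Y'$, starting with $\omega_Y^{\otimes2}$. We get an $E$-stable flag in $W$ with graded pieces $H^0(Y',\mathcal N_i)$, for $1\le i\le t$. Each $\mathcal N_i$ is an $(E/\ker\chi)$-equivariant line bundle with $H^1=0$. By Riemann–Roch,
$$\sum_i\deg\mathcal N_i=3h-3+t(g'-1).$$

Apply the construction once more, to $Y'\to Y/E$. The invariants in $H^0(\mathcal N_i)$ have dimension at most $(\deg\mathcal N_i)/p+1-g''$. Summing gives the first inequality in (5). The others follow from the Hurwitz inequality $t(g'-1)\le h-1$ and from $|E|\le4h+4$. $\square$

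**Proposition 4.2.** *Let $H\subset\operatorname{Aut}Y$ be a nontrivial $p$-group. If $p\ge11$ or $h\ge150$, then $W$ is faithful and large for $H$.*

*Proof.* For a subgroup of order $p$ with quotient of genus $g_0$, the Hurwitz formula reads
$$2h-2=p(2g_0-2)+(p-1)f,$$
where each branch point contributes at least $2$ to $f$. So either $h\ge p-1$, or $g_0=0$, $f=3$ and $h=(p-1)/2$. Under our hypotheses $h\ge5$. Hence $\omega_Y^{\otimes2}$ is very ample and $W$ is faithful.

Let $|H|=p^r$. We verify (1) for the flags of Lemma 4.1, writing $q=q(\theta)$.

**The case $p\ge11$.** By Cauchy–Schwarz, $q\ge\frac14\big((3h-3)^2/b-b\big)$. So a bound $b\le ch/p$ implies
$$q\ge\frac p4\left(\frac{9(h-2)}c-\frac{ch}{121}\right). \tag{6}$$

Suppose $r\ge2$. Then $H$ has an abelian subgroup of order $p^2$, so $h\ge30$. Hence $r\le2\log_{11}h\le h/10$. Taking $c=8$ in (6) gives $q\ge ph/5>2(p-1)r$.

Suppose $r=1$ and $h\ge p-1$. Then (5) allows $c=5$. Since $h\ge10$, (6) gives $q>3p$.

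Suppose $r=1$ and $h=(p-1)/2$. Artin–Schreier theory identifies $Y$ with $y^p-y=x^2$, with $H$ generated by $y\mapsto y+1$. The divisor of $dx$ is $(p-3)\infty$, and $x,y$ have poles of orders $p,2$. So $W$ has the basis
$$y^i\,dx^{\otimes2}\quad(0\le i\le p-3),\qquad xy^i\,dx^{\otimes2}\quad\big(0\le i\le(p-7)/2\big).$$
The Jordan blocks have sizes $p-2$ and $(p-5)/2\ge3$. Thus
$$q\ge(p-1)(p-3)/4+2>2(p-1).$$

**The case $p\le7$, $h\ge150$.** We use $q\ge3h-3-b$ and $r\le\log_p(8h^2)$. For $p=3,5,7$, (5) gives
$$q\ge(3-8/p)h-3>2(p-1)\log_p(8h^2).$$
The last inequality holds at $h=150$, and its left side grows faster from there on. The closest case is $p=3$, where the left side is $47$ and the right side is less than $44.1$.

Let $p=2$. If $g''\ge1$, then (5) gives $q\ge h-1$. If $g''=0$, it gives
$$2q\ge3h-3-t(g'+1).$$
We claim that $t(g'+1)\le2h+6$.

* If $g'=0$, this follows from $2t\le4h+4$.
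* If $g'\ge3$, then $t(g'+1)\le2t(g'-1)\le2h-2$.
* If $g'\in\{1,2\}$, at most $2^{g'}\le4$ characters of the cover $Y\to Y'$ are unramified. Every other character has conductor of degree at least $2$. The conductor–discriminant formula gives $2h-2\ge t(2g'-2)+2(t-4)$. Hence $t(g'+1)\le2tg'\le2h+6$.

So in every case $q\ge(h-9)/2>2\log_2(8h^2)$. $\square$

**Proposition 4.3.** *Let $p\ge11$, let $C$ be a stable curve, and let $P\subset\operatorname{Aut}C$ be a $p$-group. Then $V=\operatorname{Ext}^1(\Omega_C,\mathcal O_C)^\vee$ is faithful and large for $P$.*

*Proof.* Let $S$ be the set of nodes. The dual of the local-to-global sequence for $\operatorname{Ext}$ is
$$0\to\kappa^S\to V\to\bigoplus_Y H^0\big(Y,\omega_Y^{\otimes2}(S_Y)\big)\to0 .$$
Here $Y$ runs over the normalized components, and $S_Y$ is the set of points of $Y$ over nodes. The first term is the permutation representation, because a $p$-group acts trivially on any line that it preserves.

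We build the chain required by Lemma 2.1. At each step we replace the current group by the kernel of its action on a new graded piece.

*Nodes.* Since $P$ is a $p$-group, there are equivariant surjections
$$S=S_a\to\dots\to S_0=S/P$$
whose fibres have size $1$ or $p$. They give a flag $\kappa^{S_0}\subset\dots\subset\kappa^{S_a}$, with
$$\kappa^{S_j}/\kappa^{S_{j-1}}=\bigoplus_T\kappa^T/\kappa,$$
where $T$ runs over the fibres of $S_j\to S_{j-1}$.

Treat these summands one at a time, in order of increasing $j$. When we reach $T$, the current group fixes $S_{j-1}$ pointwise and so preserves $T$. If it acts trivially on $T$, skip $T$. Otherwise its image is cyclic of order $p$ and acts on $\kappa^T/\kappa$ by a single Jordan block of size $p-1$. This piece is large by Proposition 2.4, because $(p-1)^2/4>2(p-1)$.

*Components.* The remaining group fixes every node. As its order is odd, it fixes both branches at each node. So it preserves each $Y$ and fixes $S_Y$ pointwise.

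It acts trivially on components of genus $0$, which have three fixed points. It also acts trivially on components of genus $1$, which have a fixed point, because $p\ge5$. Treat the other components one at a time. Whenever the current group acts nontrivially on $Y$, use the piece $H^0(Y,\omega_Y^{\otimes2})$ and Proposition 4.2.

The final group acts trivially on every component, so it is trivial. Lemma 2.1 applies. $\square$

## 5. Proofs of the theorems

Let $\Delta_1\subset\overline{\mathcal M}_g$ be the divisor of curves with a tail of arithmetic genus one. The next two lemmas treat tame inertia by classical arguments.

**Lemma 5.1.** *Let $C$ be a stable curve of genus $g\ge4$ over $\kappa$, and let $\tau$ be an automorphism of order $n>1$ prime to $p$. Let $\zeta$ be a primitive $n$-th root of unity. Write the eigenvalues of $\tau$ on $\operatorname{Ext}^1(\Omega_C,\mathcal O_C)^\vee$ as $\zeta^{a_i}$, with $0\le a_i<n$. Then either $\sum a_i/n\ge1$, or $C\in\Delta_1$ and $n\le6$.*

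*Proof.* In characteristic zero this is contained in [HM, §1, Theorem 2]. We reduce to that case.

The universal deformation ring of $C$ is a power series ring over the Witt vectors of $\kappa$ [DM]. Since $n$ is invertible, its variables can be chosen to be eigenvectors of $\tau$. Setting them to zero lifts $(C,\tau)$ to characteristic zero, with the same exponents $a_i$. If the generic fibre lies in $\Delta_1$, then so does $C$. $\square$

**Lemma 5.2.** *For $p\ge11$ and $g\ge4$, every section of $\omega^{\otimes m}$ on $\overline{\mathcal M}_{g,k}$ vanishes to order at least $9m$ along $\Delta_1$.*

*Proof.* The canonical class of the stack is $13\lambda-2\Delta$, where $\lambda$ is the Hodge class and $\Delta$ is the total boundary [HM, §2]. This identity passes to characteristic $p$, since the stack is smooth over $\mathbb Z$ with geometrically irreducible fibres [DM].

Attach a general pencil of plane cubics, along a base point, to a fixed smooth pointed curve of genus $g-1$. The resulting maps $\mathbb P^1\to\Delta_1$ cover a dense subset of $\Delta_1$. On such a pencil,
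$$\deg\lambda=1,\qquad\deg\Delta_0=12,\qquad\deg\Delta_1=-1,$$
and the other boundary classes have degree $0$. So $\deg\omega=-9$.

A section vanishing to order exactly $a$ along $\Delta_1$ gives a nonzero section of $\omega^{\otimes m}(-a\Delta_1)$ on a general such pencil. Hence $a-9m\ge0$. $\square$

We also use the following observation. Along a dominant generically finite map, a divisorial valuation restricts to a divisorial valuation. A form regular at the restricted valuation pulls back to a form regular at the original one.

**Proof of Theorem A.** Let $\eta\in H^0(\overline{\mathcal M}_{g,k},\omega^{\otimes m})$, and let $w$ be a divisorial valuation of $k(\overline M_g)$. It has a centre because $\overline M_g$ is proper. The generic curve has no nontrivial automorphism, so §3 applies.

If $P\ne1$, then $A\ge1$ by Propositions 4.3 and 3.2. If $P=1$, then Proposition 3.2 and Lemma 5.1 give $A\ge1$, unless $\xi\in\Delta_1$ and $n\le6$. Whenever $A\ge1$, formula (2) gives $\operatorname{ord}_w\eta\ge0$.

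In the remaining case $A\ge0$, and a local equation of $\Delta_1$ has valuation at least $1/n\ge1/6$. Lemma 5.2 gives $v(\eta)\ge9m/6>m$. So (2) again gives $\operatorname{ord}_w\eta\ge0$. Thus $\eta$ is everywhere regular.

An everywhere regular form on $\overline M_{g,\mathbb C}$ is regular in codimension one on each étale chart of the stack, so it defines a section of $\omega^{\otimes m}$. Also $H^0(\overline{\mathcal M}_{g,\mathbb Z},\omega^{\otimes m})$ is free of finite rank, and its reduction modulo $p$ injects into the sections over $\mathbb F_p$. Therefore
$$P_m(\overline M_{g,\mathbb C})\le h^0(\overline{\mathcal M}_{g,\mathbb C},\omega^{\otimes m})\le h^0(\overline{\mathcal M}_{g,k},\omega^{\otimes m})\le P_m(\overline M_{g,k}).$$
General type for $g\ge22$ now follows from the result over $\mathbb C$ [HM, EH, FJP].

Finally, suppose $Z\times\mathbb P^1\dashrightarrow\overline M_{g,k}$ is dominant, separable and generically finite, with $Z$ smooth and $g\ge22$. A nonzero everywhere regular form would pull back to a nonzero regular pluricanonical form on $Z\times\mathbb P^1$. There is no such form. $\square$

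**Proof of Theorem B.** The variety $M_{g,k}$ has finite quotient singularities, so it is normal and $\mathbb Q$-Gorenstein. Let $w$ be a divisorial valuation centred on it. The curve $\xi$ is then smooth, and $V$ is its space of quadratic differentials. Proposition 4.2, Lemma 5.1 and Proposition 3.2 give $A\ge1$.

Let $\eta$ be a local generator of a Cartier multiple $mK_{M_g}$ near the centre of $w$. Its pullback to an étale chart of the stack is regular in codimension one, hence regular. By (2), $\operatorname{ord}_w\eta\ge0$. So every discrepancy is nonnegative. $\square$
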